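# Existence analysis of the compressible primitive equations with constant viscosities

Claude

*Autonomous unpublished manuscript*

**Abstract.** The three-dimensional compressible primitive equations with constant viscosities are shown to have global weak solutions for arbitrary finite-energy data, vacuum included. The pressure may be any strictly increasing function of superquadratic, polynomially bounded growth, for instance $\rho^\gamma$ with $\gamma>2$. Previous large-data results in three dimensions require degenerate viscosities that control the density gradient. Here the fluid column is treated as a mixture of horizontal layers. Convexity of the energy produces a nonnegative defect that measures both the oscillations of the density and the high frequencies of the vertical mass flux. This defect is estimated through the effective viscous flux. For power laws, weak–strong uniqueness is also proved.

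## 1. Introduction

This paper deals with viscous compressible flows in hydrostatic balance. Such flows are described by the compressible primitive equations, which go back to the atmospheric model of Lions, Temam, and Wang [14]. The vertical velocity has no evolution equation and does not enter the energy. It is recovered from the mass balance at the price of one derivative of the density. For constant viscosities no such derivative is controlled, and the existence of large-data solutions in three dimensions has remained open. We prove it for superquadratic pressures.

### 1.1. Balance equations

Let $\mathbb T^2=\mathbb R^2/\mathbb Z^2$ and $\Omega=\mathbb T^2\times(0,1)$, with points $(x,z)$. The operators $\nabla$, $\operatorname{div}$, and $\Delta$ act on $x$ only. The density $\rho$, the horizontal velocity $v\in\mathbb R^2$, and the vertical velocity $w$ satisfy

$$\partial_t\rho+\operatorname{div}(\rho v)+\partial_z(\rho w)=0,\tag{1.1}$$

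$$\partial_t(\rho v)+\operatorname{div}(\rho v\otimes v)+\partial_z(\rho wv)+\nabla p(\rho)=\mathcal Lv+\rho F(v),\tag{1.2}$$

$$\partial_zp(\rho)=0,\tag{1.3}$$

together with

$$w=0,\quad\partial_zv=0\quad\text{at }z\in\{0,1\},\qquad(\rho,\rho v)|_{t=0}=(\rho_0,m_0).\tag{1.4}$$

Since $p$ will be strictly increasing, (1.3) means that $\rho=\rho(t,x)$.

### 1.2. Notation

We fix $T>0$ and set $Q=(0,T)\times\mathbb T^2$ and $\Omega_T=(0,T)\times\Omega$. The norm of $L^q(\mathbb T^2)$ is $\|\cdot\|_q$. We write

$$\bar v=\int_0^1v\,dz,\qquad\tilde v=v-\bar v,\qquad V=\int_0^z\tilde v\,dz'.$$

Note that $V=0$ at $z\in\{0,1\}$. We also use the space

$$\mathcal H=L^2\big((0,T)\times(0,1);H^{-1}(\mathbb T^2)\big),\qquad\|g\|_{H^{-1}}=\|(1-\Delta)^{-1/2}g\|_2,$$

and denote by $\langle\cdot,\cdot\rangle$ its duality with $L^2((0,T)\times(0,1);H^1(\mathbb T^2))$.

### 1.3. Constitutive equations and hypotheses

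The viscous term and the force are

$$\mathcal Lv=\mu\Delta v+(\mu+\lambda)\nabla\operatorname{div}v+\kappa\partial_z^2v,\qquad F(v)=b-fv^\perp,$$

where $f$ is the Coriolis parameter. The bilinear form of $-\mathcal L$ and the energy are

$$\mathfrak a(v,\varphi)=\int_\Omega\big(\mu\nabla v:\nabla\varphi+(\mu+\lambda)\operatorname{div}v\operatorname{div}\varphi+\kappa\,\partial_zv\cdot\partial_z\varphi\big),$$

$$E=\int_\Omega\Big(\frac12\rho|v|^2+P(\rho)\Big),\qquad P(\rho)=\rho\int_1^\rho\frac{p(s)}{s^2}\,ds.$$

We assume the following.

* **(H1)** *Viscosities:* $\mu$, $\lambda$, $\kappa$ are constants with $\mu>0$, $\kappa>0$, and $\nu:=2\mu+\lambda>0$.
* **(H2)** *Pressure:* $p\in C([0,\infty))\cap C^1((0,\infty))$ is strictly increasing and bounded by a polynomial, $p(0)=0$, and $p(\rho)/\rho^2\to\infty$ as $\rho\to\infty$.
* **(H3)** *Forces:* $b\in L^\infty(\Omega_T;\mathbb R^2)$ and $f\in L^\infty(\mathbb T^2)$.
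* **(H4)** *Data:* $\rho_0=\rho_0(x)\ge0$ has positive mass, $m_0=0$ on $\{\rho_0=0\}$, and $E_0:=\int_\Omega(|m_0|^2/(2\rho_0)+P(\rho_0))<\infty$.

By (H2), the function $P$ is convex and bounded below, and $P(\rho)/\rho^2\to\infty$.

**Remark 1.1** (Discussion of the hypotheses). The growth condition restricts $p$ only at infinity. It holds for $p=\rho^\gamma$ with $\gamma>2$, which includes the Tait exponent of water, and for $p=\rho^2\log(1+\rho)$. The power laws with $1\le\gamma\le2$ are not covered. For $\gamma=2$, the bounds of Section 3 remain valid, but our compactness argument fails.

**Remark 1.2** (Gravity). Consider a barotropic fluid of density $\varrho$ between two plates, $0<y<H$, under gravity $g$. Let $\Pi$ be the Legendre transform of its free energy. Hydrostatic balance says that the chemical potential equals $\xi(t,x)-gy$. The mass and the pressure of a column are therefore

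$$\rho=\int_0^H\Pi'(\xi-gy)\,dy,\qquad p=\int_0^H\Pi(\xi-gy)\,dy,$$

and $\nabla p=\rho\nabla\xi$. In the mass coordinate $z=\rho^{-1}\int_0^y\varrho$, the inviscid equations take the form (1.1)–(1.3). For the law $\varrho^\gamma$ with $\gamma>2$, the resulting function $p(\rho)$ satisfies (H2). Thus gravity is included if the eddy viscosities are prescribed in the mass coordinate. We do not treat gravity combined with a viscous term written in Cartesian coordinates.

### 1.4. Solution concept and main results

Averaging (1.1) in $z$ and using (1.4), we find that (1.1) is equivalent to

$$\partial_t\rho+\operatorname{div}(\rho\bar v)=0,\qquad\rho w=\Gamma:=-\operatorname{div}(\rho V).\tag{1.5}$$

The vertical velocity enters (1.2) only through the mass flux $\Gamma$. The product $\Gamma v$ is well defined if $\Gamma\in\mathcal H$.

**Definition 1.3.** A pair $(\rho,v)$ is a *finite-energy weak solution* to (1.1)–(1.4) if the following conditions hold.

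1. We have $0\le\rho\in C_{\rm weak}([0,T];L^2(\mathbb T^2))$, $p(\rho)\in L^1(Q)$, $v\in L^2(0,T;H^1(\Omega))$, and $\Gamma\in\mathcal H$.
2. The equations (1.5) hold in distributions, and $\rho(0)=\rho_0$.
3. For all $\varphi\in C_c^\infty([0,T)\times\overline\Omega;\mathbb R^2)$,
$$\begin{aligned}\int_{\Omega_T}&\big(\rho v\cdot\partial_t\varphi+\rho v\otimes v:\nabla\varphi+p(\rho)\operatorname{div}\varphi+\rho F(v)\cdot\varphi\big)\\&+\langle\Gamma,v\cdot\partial_z\varphi\rangle-\int_0^T\mathfrak a(v,\varphi)\,dt+\int_\Omega m_0\cdot\varphi(0)=0.\end{aligned}\tag{1.6}$$
4. For a.e. $\tau\in(0,T)$,
$$E(\tau)+\int_0^\tau\mathfrak a(v,v)\,dt\le E_0+\int_0^\tau\!\!\int_\Omega\rho b\cdot v.\tag{1.7}$$

Suppose that $p=\rho^\gamma$ with $\gamma>2$. Then $\rho V\in L^2(\Omega_T)$, because $|V|\le\|v\|_{L^2(0,1)}$ and the latter function belongs to $L^2(0,T;H^1(\mathbb T^2))$. In this case the duality in (1.6) is the Lebesgue integral $\int_{\Omega_T}\rho V\cdot\nabla(v\cdot\partial_z\varphi)$.

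**Theorem 1.4** (Large-data existence). *Let (H1)–(H4) hold and let $T>0$. Then (1.1)–(1.4) has a finite-energy weak solution. It satisfies in addition $\rho\,p(\rho)\in L^1(Q)$ and $\partial_z\Gamma\in\mathcal H$.*

**Theorem 1.5** (Weak–strong uniqueness). *Let (H1), (H3), and (H4) hold, and let $p=\rho^\gamma$ with $\gamma>2$. Suppose that (1.1)–(1.4) has a solution with density $0<r\in C^1(\overline Q)$ and horizontal velocity $U\in C^2(\overline{\Omega_T})$. Then every finite-energy weak solution with the same data equals $(r,U)$.*

### 1.5. Key ideas of the proof

The argument has a parallel in the work of Bulíček, Jüngel, Pokorný, and Zamponi on mixtures [2]. There the effective viscous flux supplies a single scalar relation for many oscillating partial densities. This relation suffices because the dissipation makes the relative chemical potentials compact. Once the compact quantities are discarded, a defect $W_k$ remains. It has a sign by convexity of the free energy, and it controls the oscillations.

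To see the parallel, regard the column as a mixture of its layers. The momenta $\rho v(z)$ play the part of the partial densities. The velocities, which are the derivatives of the energy with respect to these momenta, play the part of the potentials. The vertically averaged momentum equation contains the Reynolds stress $\rho\int_0^1\tilde v\otimes\tilde v\,dz$, which oscillates with $\rho$ and acts as an anisotropic pressure.

We test this equation with $\nabla(k^2-\Delta)^{-1}\rho$. The inertial terms then split exactly into a part containing only relative velocities $v(x,z)-v(x',z)$ and a convexity gap. The first part is small for large $k$. The gap has the favourable sign, and it is a norm of the vertical mass flux. We obtain the defect

$$W_k=\int_{\mathbb T^2}p(\rho)\big(\rho-k^2(k^2-\Delta)^{-1}\rho\big)\,dx+\int_0^1\big\|(k^2-\Delta)^{-1/2}\partial_z\Gamma\big\|_2^2\,dz.$$

Here $k$ is a frequency, whereas in [2] it is a truncation level. The choice $k=1$ gives a priori bounds for the pressure and for $\Gamma$. The limit $k\to\infty$ gives the strong convergence of both $\rho$ and $\Gamma$.

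Several other tools are classical.

* Test functions of the type $\nabla\Delta^{-1}\rho$ and the comparison of $\rho\log\rho$ are due to Lions [13].
* The symmetrization of a singular kernel is used as by Delort [4].
* Measuring compactness by a family of kernels is in the spirit of Bresch and Jabin [1].
* The approximation follows Feireisl, Novotný, and Petzeltová [9].

### 1.6. State of the art and originality of the paper

The incompressible viscous primitive equations are globally well posed [3]. For the compressible system with one horizontal variable, global solutions were found by Gatapov and Kazhikhov [11] and by Ersoy and Ngom [6].

With two horizontal variables, the large-data theory concerns viscosities that are proportional to the density. Ersoy, Ngom, and Sy [7] studied the stability of weak solutions. Existence was proved by Liu and Titi [15] and by Wang, Dou, and Jiu [18]. These works rest on the Bresch–Desjardins entropy, which controls $\nabla\sqrt\rho$ and thereby the vertical velocity. That entropy is not available under (H1).

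For constant viscosities, Liu and Titi [16] constructed local strong solutions. Gao, Nečasová, and Tang [10] proved weak–strong uniqueness in a class of weak solutions whose existence was assumed.

The theory of the compressible Navier–Stokes equations [9, 13] has recently been extended to smaller exponents by Hong, Peng, and Zhu [12] and by Yu [19]. It relies on a Sobolev bound for all components of the velocity, which is missing here.

To our knowledge, Theorem 1.4 is the first global large-data existence result for the three-dimensional system with constant viscosities, for any pressure law.

Section 2 collects auxiliary results, and Section 3 derives the a priori estimates for a regularized system. Section 4 removes the regularization, and Section 5 constructs the regularized solutions. Theorem 1.5 is proved in Section 6.

## 2. Auxiliary results

For $k\ge1$, let

$$Y_k=(k^2-\Delta)^{-1},\qquad J_k=k^2Y_k.$$

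On periodic functions, $Y_k$ is the convolution with the Bessel kernel $G_k(y)=G_1(ky)$ on $\mathbb R^2$. The function $k^2G_k$ is an even probability density, and

$$|\nabla^2G_k(y)|\le C|y|^{-2}e^{-k|y|/2}\quad(y\neq0),\qquad\|\nabla Y_kg\|_4\le Ck^{-1/2}\|g\|_2.\tag{2.1}$$

The second bound follows from Young's inequality, since $\|\nabla G_k\|_{L^{4/3}}=Ck^{-1/2}$.

We write $\delta_yg=g(\cdot+y)-g$. For $m\in L^2(\mathbb T^2;\mathbb R^2)$, we set

$$B_k(m)=\|Y_k^{1/2}\operatorname{div}m\|_2^2=-\int_{\mathbb T^2}m\cdot\nabla Y_k\operatorname{div}m.$$

**Lemma 2.1** (Relative velocities). *For $0\le\rho\in L^4(\mathbb T^2)$ and $v\in H^1(\mathbb T^2;\mathbb R^2)$, define*

$$\mathcal C_k(\rho,v)=\int_{\mathbb T^2}\rho v\otimes v:\nabla^2Y_k\rho+B_k(\rho v).$$

*Then, for all $L>0$ and $k\ge1$,*

$$|\mathcal C_k(\rho,v)|\le C\big(L^2k^{-2}+\|\rho1_{\{\rho>L\}}\|_2\|\rho\|_2\big)\|\nabla v\|_2^2.\tag{2.2}$$

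*Proof.* We claim that

$$\mathcal C_k(\rho,v)=\frac12\int_{\mathbb T^2}\int_{\mathbb R^2}\rho(x)\rho(x+y)\,\nabla^2G_k(y):\delta_yv(x)\otimes\delta_yv(x)\,dy\,dx.\tag{2.3}$$

For smooth $\rho$ and $v$, the definition gives

$$\mathcal C_k(\rho,v)=-\int_{\mathbb T^2}\int_{\mathbb R^2}\rho(x)\rho(x+y)\,\nabla^2G_k(y):v(x)\otimes\delta_yv(x)\,dy\,dx.$$

The Dirac mass in the distribution $\nabla^2G_k$ does not contribute, because $\delta_0v=0$. We substitute $(x,y)\mapsto(x+y,-y)$ and average the two expressions. This proves (2.3) for smooth functions.

To estimate the right-hand side of (2.3), put $\rho^L=\rho1_{\{\rho>L\}}$. Then

$$\rho(x)\rho(x+y)\le L^2+\rho^L(x)\rho(x+y)+\rho(x)\rho^L(x+y).$$

By (2.1) and $\|\delta_yv\|_2\le|y|\|\nabla v\|_2$, the first term contributes at most $CL^2k^{-2}\|\nabla v\|_2^2$. By the Cauchy–Schwarz inequality in $(x,y)$, each of the other two terms contributes at most

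$$C\|\rho^L\|_2\|\rho\|_2\bigg(\int_{\mathbb R^2}\frac{\|\delta_yv\|_4^4}{|y|^4}\,dy\bigg)^{1/2}.$$

The last factor is bounded by $C\|\nabla v\|_2^2$. This is the Sobolev embedding $H^1(\mathbb T^2)\hookrightarrow W^{1/2,4}(\mathbb T^2)$ [17, Section 2.7.1], applied to $v$ minus its mean.

The same estimates show that the right-hand side of (2.3) is continuous on $L^4\times H^1$. So is the left-hand side, by the Calderón–Zygmund inequality. Hence (2.3) and (2.2) hold in general. ∎

Let now $0\le\rho\in\bigcap_{q<\infty}L^q(\mathbb T^2)$ and $v\in H^1(\Omega)$. Since $\partial_z\Gamma=-\operatorname{div}(\rho\tilde v)$, the defect from Section 1.5 is

$$W_k=\int_{\mathbb T^2}p(\rho)(\rho-J_k\rho)+\int_0^1B_k(\rho\tilde v)\,dz.$$

**Lemma 2.2** (Properties of the defect). *Both terms of $W_k$ are nonnegative, and*

$$\int_0^1B_k(\rho v)\,dz-B_k(\rho\bar v)=\int_0^1B_k(\rho\tilde v)\,dz,\tag{2.4}$$

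$$\int_0^1\|(1-J_k)\partial_z\Gamma\|_{H^{-1}}^2\,dz\le W_k.\tag{2.5}$$

*Moreover, for every $\delta>0$ there is $C_\delta$, depending only on $\delta$ and $p$, such that*

$$\|\rho-J_k\rho\|_1\le\delta\big(1+2\|\rho\|_2^2\big)+C_\delta W_k.\tag{2.6}$$

*Proof.* The form $B_k$ is quadratic and $\int_0^1\rho\tilde v\,dz=0$. This gives (2.4). Since $G_k$ is even and $p$ is increasing,

$$\int_{\mathbb T^2}p(\rho)(\rho-J_k\rho)=\frac12\int_{\mathbb T^2}\int_{\mathbb R^2}k^2G_k(y)\,\delta_yp(\rho)\,\delta_y\rho\,dy\,dx\ge0.$$

Inequality (2.5) follows from Plancherel's identity and

$$\frac{\zeta^4}{(k^2+\zeta^2)^2(1+\zeta^2)}\le\frac1{k^2+\zeta^2}.$$

Finally, for all $s,s'\ge0$,

$$|s-s'|\le\delta(1+s^2+s'^2)+C_\delta\big(p(s)-p(s')\big)(s-s').$$

This is clear if $|s-s'|\le\delta$ or $\max\{s,s'\}\ge1/\delta$. Otherwise it follows from compactness and the strict monotonicity of $p$. We take $s=\rho(x+y)$ and $s'=\rho(x)$, and integrate against $k^2G_k(y)$ to obtain (2.6). ∎

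**Lemma 2.3** (Kinetic energy). *Let $0\le\rho_n\to\rho$ in $L^1(Q)$ and $v_n\rightharpoonup v$ in $L^2(0,T;H^1(\Omega))$. Suppose that $\rho_n^2$ and $\rho_n|v_n|^2$ are bounded in $L^\infty(0,T;L^1(\Omega))$. Suppose also that, for every $\varphi$ in a dense subspace of $H^1(\Omega)$, the functions $t\mapsto\int_\Omega\rho_nv_n\cdot\varphi$ are bounded in $BV(0,T)$ for large $n$. Then*

$$\sqrt{\rho_n}\,v_n\to\sqrt\rho\,v\quad\text{strongly in }L^2(\Omega_T).$$

*Proof.* We have $\sqrt{\rho_n}\to\sqrt\rho$ in $L^2(Q)$. Hence $\sqrt{\rho_n}v_n\rightharpoonup\sqrt\rho v$ in $L^2(\Omega_T)$ and $\rho_nv_n\rightharpoonup\rho v$ in $L^1(\Omega_T)$.

The momenta are bounded in $L^\infty(0,T;L^{4/3}(\Omega))$, and $L^{4/3}(\Omega)$ embeds compactly into $H^1(\Omega)^*$. Thus, given $\delta>0$, there are finitely many $\varphi_i$ in the dense subspace such that

$$\|g\|_{H^1(\Omega)^*}\le\delta\|g\|_{L^{4/3}(\Omega)}+\sum_i\Big|\int_\Omega g\cdot\varphi_i\Big|\quad\text{for all }g\in L^{4/3}(\Omega).$$

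By Helly's theorem, $\rho_nv_n\to\rho v$ in $L^2(0,T;H^1(\Omega)^*)$. Pairing with $v_n$ gives $\int_{\Omega_T}\rho_n|v_n|^2\to\int_{\Omega_T}\rho|v|^2$, and the claim follows. ∎

We also use the following form of Poincaré's inequality. If $\rho\ge0$, $\int_{\mathbb T^2}\rho\ge c>0$, and $\|\rho\|_2\le1/c$, then

$$\|v\|_{H^1(\Omega)}^2\le C\Big(\mathfrak a(v,v)+\int_\Omega\rho|v|^2\Big).\tag{2.7}$$

Indeed, $\mathfrak a$ controls the full gradient by (H1), and the mean $\langle v\rangle_\Omega$ satisfies

$$|\langle v\rangle_\Omega|\int_\Omega\rho\le\int_\Omega\rho|v|+\|\rho\|_2\|v-\langle v\rangle_\Omega\|_{L^2(\Omega)}.$$

## 3. A priori estimates

For $\varepsilon\in(0,1/2)$, we add horizontal diffusion to both conserved quantities:

$$\partial_t\rho+\operatorname{div}(\rho\bar v)=\varepsilon\Delta\rho,\tag{3.1}$$

$$\partial_t(\rho v)+\operatorname{div}(\rho v\otimes v)+\partial_z(\Gamma v)+\nabla p(\rho)=\mathcal Lv+\rho F(v)+\varepsilon\Delta(\rho v).\tag{3.2}$$

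As before, $\Gamma=-\operatorname{div}(\rho V)$. Equation (3.2) is understood as (1.6) with the additional term $\varepsilon\int_{\Omega_T}\rho v\cdot\Delta\varphi$.

With a standard mollifier $\eta_\varepsilon$ in $x$, the data are

$$\rho_{0,\varepsilon}=(1-\varepsilon)\rho_0*\eta_\varepsilon+\varepsilon,\qquad m_{0,\varepsilon}=(1-\varepsilon)m_0*\eta_\varepsilon.$$

They converge to $(\rho_0,m_0)$ in $L^2\times L^1$. The energy is convex in $(\rho,m)$ and $P(1)=0$, so their energy is at most $(1-\varepsilon)E_0$.

Set $H(\rho)=\int_{\mathbb T^2}\rho\log\rho$. The next result is proved in Section 5.

**Proposition 3.1.** *Problem (3.1)–(3.2) has a solution with $\rho\ge0$,*

$$\rho\in C_{\rm weak}([0,T];L^q(\mathbb T^2))\cap L^2(0,T;H^1(\mathbb T^2))\quad\text{for all }q<\infty,$$

*and $v\in L^2(0,T;H^1(\Omega))$. It satisfies (1.7) with $(1-\varepsilon)E_0$ in place of $E_0$, as well as*

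$$\int_Q\rho^2\operatorname{div}\bar v\le\|\rho_{0,\varepsilon}\|_2^2,\qquad\int_Q\rho\operatorname{div}\bar v\le H(\rho_{0,\varepsilon})-H(\rho(T)).\tag{3.3}$$

In the rest of this section, $(\rho,v)$ is such a solution, and the constants do not depend on $\varepsilon$, $k$, or $L$.

The mass is conserved. The energy inequality, Gronwall's lemma, and (2.7) give

$$\operatorname*{ess\,sup}_{t}\Big(\int_\Omega\big(\rho|v|^2+|P(\rho)|\big)+\|\rho\|_2+\|\rho v\|_{L^{4/3}(\Omega)}\Big)+\|v\|_{L^2(0,T;H^1(\Omega))}\le C.\tag{3.4}$$

Since $P$ is superquadratic, there is a bounded function $\omega$, independent of $\varepsilon$, such that

$$\operatorname*{ess\,sup}_t\|\rho1_{\{\rho>L\}}\|_2\le\omega(L),\qquad\omega(L)\to0\quad\text{as }L\to\infty.\tag{3.5}$$

**Lemma 3.2** (Effective viscous flux inequality). *For all $k\ge1$ and $L>0$,*

$$\int_0^TW_k\,dt\le\nu\int_Q(\rho-J_k\rho)\operatorname{div}\bar v+C\big(k^{-1/2}+L^2k^{-2}+\omega(L)+\varepsilon k^2\big).\tag{3.6}$$

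*Proof.* Let $\phi=Y_k\rho$, so that $\Delta\phi=J_k\rho-\rho$, and set

$$I(t)=\int_{\mathbb T^2}\rho\bar v\cdot\nabla\phi.$$

By (2.1) and (3.4), $|I|\le Ck^{-1/2}$.

We test (3.2) with $\nabla\phi$ and express $\partial_t\phi$ through (3.1). The test function does not depend on $z$, so the vertical flux and the vertical viscosity drop out. Since $\mathfrak a(v,\nabla\phi)=\nu\int\operatorname{div}\bar v\,\Delta\phi$, we find

$$\begin{aligned}\frac{dI}{dt}={}&\int_\Omega\rho v\otimes v:\nabla^2\phi+B_k(\rho\bar v)-\int_{\mathbb T^2}\big(p(\rho)-\nu\operatorname{div}\bar v\big)(\rho-J_k\rho)\\&+\int_\Omega\rho F(v)\cdot\nabla\phi+2\varepsilon\int_{\mathbb T^2}\rho\bar v\cdot\nabla\Delta\phi.\end{aligned}\tag{3.7}$$

To justify (3.7), first replace $\phi$ by a Fourier partial sum. The Fourier coefficients of $\rho$ and $\rho\bar v$ are absolutely continuous in time, so the product rule applies. We may pass to the limit in the partial sums because, for fixed $\varepsilon$,

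$$\rho\in L^2(0,T;H^1),\qquad\rho,\ p(\rho)\in L^\infty(0,T;L^2),\qquad\rho\bar v\in L^2(Q),\qquad\int_0^1\rho|v|^2dz\in L^1(0,T;L^2).$$

By the definition of $\mathcal C_k$ and by (2.4), the first two terms on the right-hand side of (3.7) equal

$$\int_0^1\mathcal C_k(\rho,v)\,dz-\int_0^1B_k(\rho\tilde v)\,dz.$$

The last term equals $2\varepsilon k^2I+\varepsilon\int\rho^2\operatorname{div}\bar v$. Therefore

$$\begin{aligned}W_k={}&-\frac{dI}{dt}+\nu\int_{\mathbb T^2}(\rho-J_k\rho)\operatorname{div}\bar v+\int_0^1\mathcal C_k(\rho,v)\,dz\\&+\int_\Omega\rho F(v)\cdot\nabla\phi+2\varepsilon k^2I+\varepsilon\int_{\mathbb T^2}\rho^2\operatorname{div}\bar v.\end{aligned}$$

We integrate over $(0,T)$. By Lemma 2.1, (3.4), and (3.5), the term with $\mathcal C_k$ contributes at most $C(L^2k^{-2}+\omega(L))$. The force contributes at most $Ck^{-1/2}$, by (2.1) and (3.4). The last term contributes at most $C\varepsilon$, by (3.3). This proves (3.6). ∎

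**Lemma 3.3** (Estimates for the pressure and the vertical mass flux). *We have*

$$\int_Q\rho\,p(\rho)+\|\partial_z\Gamma\|_{\mathcal H}+\|\Gamma\|_{\mathcal H}\le C.$$

*Proof.* Taking $k=L=1$ in (3.6) and using (3.4), we obtain $\int_0^TW_1\,dt\le C$. The second term of $W_1$ is $\int_0^1\|\partial_z\Gamma\|_{H^{-1}}^2dz$. Since $\Gamma=0$ at $z=0$, both bounds for $\Gamma$ follow.

Next, $0\le J_1\rho\le C\|\rho\|_2\le C_*$. Consequently,

$$p(\rho)(\rho-J_1\rho)\ge\tfrac12\rho\,p(\rho)-C_*\,p(2C_*),$$

which gives the bound for the pressure. ∎

## 4. Weak sequential compactness

Let $(\rho_\varepsilon,v_\varepsilon)$ be the solutions from Proposition 3.1, with fluxes $\Gamma_\varepsilon$ and defects $W_k^\varepsilon$. We let $\varepsilon\to0$ along subsequences that are not relabeled.

### 4.1. Convergence results based on a priori estimates

By (3.1), (3.4), and the Arzelà–Ascoli theorem,

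$$\rho_\varepsilon\to\rho\quad\text{in }C_{\rm weak}([0,T];L^2(\mathbb T^2)),\qquad v_\varepsilon\rightharpoonup v\quad\text{in }L^2(0,T;H^1(\Omega)).$$

By compact embedding, $\rho_\varepsilon\to\rho$ in $C([0,T];H^{-1}(\mathbb T^2))$, and for fixed $k$,

$$J_k\rho_\varepsilon\to J_k\rho\quad\text{in }C([0,T];L^2(\mathbb T^2)).\tag{4.1}$$

Hence $\rho_\varepsilon\bar v_\varepsilon\to\rho\bar v$ in distributions. Thus $\rho$ solves the continuity equation in (1.5), with $\rho(0)=\rho_0$.

We recall the theorem of DiPerna and Lions [5]. A distributional solution $\rho\in L^\infty(0,T;L^2)$ of the continuity equation with velocity in $L^2(0,T;H^1)$ is renormalized and belongs to $C([0,T];L^1)$. Approximating the function $s\log s$ by admissible renormalizations, we obtain

$$\int_Q\rho\operatorname{div}\bar v=H(\rho_0)-H(\rho(T)).\tag{4.2}$$

### 4.2. Vanishing of the defect

**Lemma 4.1.** *We have*

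$$\lim_{k\to\infty}\limsup_{\varepsilon\to0}\int_0^TW_k^\varepsilon\,dt=0.$$

*Proof.* The functional $H$ is continuous on the nonnegative functions in $L^2$. It is convex, and hence weakly lower semicontinuous. Therefore (3.3) and (4.2) imply

$$\limsup_{\varepsilon\to0}\int_Q\rho_\varepsilon\operatorname{div}\bar v_\varepsilon\le H(\rho_0)-H(\rho(T))=\int_Q\rho\operatorname{div}\bar v.$$

By (4.1), we also have $\int_QJ_k\rho_\varepsilon\operatorname{div}\bar v_\varepsilon\to\int_QJ_k\rho\operatorname{div}\bar v$. Thus (3.6) yields

$$\limsup_{\varepsilon\to0}\int_0^TW_k^\varepsilon\,dt\le\nu\int_Q(\rho-J_k\rho)\operatorname{div}\bar v+C\big(k^{-1/2}+L^2k^{-2}+\omega(L)\big).$$

Since $J_k\rho\to\rho$ in $L^2(Q)$, it remains to let first $k\to\infty$ and then $L\to\infty$. ∎

### 4.3. Strong convergence of the density and the vertical mass flux

**Lemma 4.2.** *The following convergences are strong:*

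$$\rho_\varepsilon\to\rho,\quad p(\rho_\varepsilon)\to p(\rho)\quad\text{in }L^1(Q),\qquad\sqrt{\rho_\varepsilon}\,v_\varepsilon\to\sqrt\rho\,v\quad\text{in }L^2(\Omega_T),$$

$$\partial_z\Gamma_\varepsilon\to\partial_z\Gamma,\quad\Gamma_\varepsilon\to\Gamma=-\operatorname{div}(\rho V)\quad\text{in }\mathcal H.$$

*Proof. Step 1: Density and pressure.* By (2.6), (3.4), and Lemma 4.1,

$$\lim_{k\to\infty}\limsup_{\varepsilon\to0}\|\rho_\varepsilon-J_k\rho_\varepsilon\|_{L^1(Q)}=0.$$

Together with (4.1), this gives $\rho_\varepsilon\to\rho$ in $L^1(Q)$, and we may assume convergence almost everywhere. Lemma 3.3 gives $\int_{\{\rho_\varepsilon>L\}}p(\rho_\varepsilon)\le C/L$. The pressures are therefore uniformly integrable, and they converge in $L^1(Q)$.

*Step 2: Momentum.* Let $\varphi\in C^\infty(\overline\Omega;\mathbb R^2)$. By (3.2), (3.4), and Lemma 3.3, the time derivative of $\int_\Omega\rho_\varepsilon v_\varepsilon\cdot\varphi$ is bounded in $L^1(0,T)$. The contribution of the vertical flux is at most $C\|\Gamma_\varepsilon\|_{\mathcal H}\|v_\varepsilon\|_{L^2(0,T;H^1(\Omega))}$. Lemma 2.3 now gives the convergence of $\sqrt{\rho_\varepsilon}v_\varepsilon$.

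For a.e. $(t,z)$, we have

$$\|\rho_\varepsilon v_\varepsilon-\rho v\|_1\le\|\sqrt{\rho_\varepsilon}\|_2\,\|\sqrt{\rho_\varepsilon}v_\varepsilon-\sqrt\rho v\|_2+\|\sqrt{\rho_\varepsilon}-\sqrt\rho\|_2\,\|\sqrt\rho v\|_2.$$

Since $\sqrt\rho v\in L^\infty(0,T;L^2(\Omega))$, it follows that

$$\rho_\varepsilon v_\varepsilon\to\rho v\quad\text{in }L^2\big((0,T)\times(0,1);L^1(\mathbb T^2)\big).$$

The same holds for $\rho_\varepsilon\tilde v_\varepsilon$.

*Step 3: Vertical mass flux.* For fixed $k$, the operator $J_k$ maps $L^1(\mathbb T^2)$ boundedly into $L^2(\mathbb T^2)$. By Step 2, the sequence

$$J_k\partial_z\Gamma_\varepsilon=-\operatorname{div}J_k(\rho_\varepsilon\tilde v_\varepsilon)$$

converges in $\mathcal H$. By (2.5) and Lemma 4.1,

$$\lim_{k\to\infty}\limsup_{\varepsilon\to0}\|(1-J_k)\partial_z\Gamma_\varepsilon\|_{\mathcal H}=0.$$

Hence $(\partial_z\Gamma_\varepsilon)$ is a Cauchy sequence in $\mathcal H$. Its limit is $-\operatorname{div}(\rho\tilde v)$, again by Step 2. Integration in $z$ completes the proof. ∎

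*Proof of Theorem 1.4.* By Lemma 4.2, the terms $\rho_\varepsilon v_\varepsilon$, $\rho_\varepsilon v_\varepsilon\otimes v_\varepsilon$, $p(\rho_\varepsilon)$, and $\rho_\varepsilon F(v_\varepsilon)$ converge in $L^1(\Omega_T)$ to the corresponding expressions in $(\rho,v)$. In the term $\langle\Gamma_\varepsilon,v_\varepsilon\cdot\partial_z\varphi\rangle$, the first factor converges strongly and the second weakly. The viscous term is linear, and $\varepsilon\int_{\Omega_T}\rho_\varepsilon v_\varepsilon\cdot\Delta\varphi\to0$. This proves (1.6).

Along a subsequence, the kinetic energies converge for a.e. time. Fatou's lemma and the weak lower semicontinuity of the dissipation then give (1.7). Finally, $\rho\,p(\rho)\in L^1(Q)$ by Lemma 3.3 and Fatou's lemma. ∎

## 5. The approximate scheme

We prove Proposition 3.1. Throughout this section, $\varepsilon$ is fixed.

### 5.1. Formulation of the approximate equations

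Let $X_n$ be the space of $\mathbb R^2$-valued functions that are trigonometric polynomials in $x$ and algebraic polynomials in $z$, both of degree at most $n$. The union of these spaces is dense in $C^2(\overline\Omega;\mathbb R^2)$.

We look for $v\in C([0,T];X_n)$ and for a solution $\rho$ of (3.1) with $\rho(0)=\rho_{0,\varepsilon}$ such that, for all $\varphi\in X_n$,

$$\begin{aligned}\frac d{dt}\int_\Omega\rho v\cdot\varphi+\mathfrak a(v,\varphi)=\int_\Omega\big(&\rho v\otimes v:\nabla\varphi+\rho V\cdot\nabla(v\cdot\partial_z\varphi)+p(\rho)\operatorname{div}\varphi\\&+\rho F(v)\cdot\varphi+\varepsilon\rho v\cdot\Delta\varphi\big).\end{aligned}\tag{5.1}$$

The initial value $v(0)$ is the orthogonal projection of $m_{0,\varepsilon}/\rho_{0,\varepsilon}$ onto $X_n$ in $L^2(\Omega;\rho_{0,\varepsilon}\,dx\,dz)$. The initial energy is then at most $(1-\varepsilon)E_0$.

Given $v$, the linear parabolic equation (3.1) has a unique solution, which is smooth in $x$. By the maximum principle,

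$$e^{-A(t)}\min\rho_{0,\varepsilon}\le\rho(t)\le e^{A(t)}\max\rho_{0,\varepsilon},\qquad A(t)=\int_0^t\|\operatorname{div}\bar v\|_\infty\,ds.\tag{5.2}$$

The $L^2$ estimate for the difference of two solutions shows that $v\mapsto\rho$ is Lipschitz from bounded sets of $C([0,\tau];X_n)$ into $C([0,\tau];L^2)$. By (5.2), the mass matrix in (5.1) is invertible. The right-hand side of (5.1) contains no derivative of $\rho$. Banach's fixed-point theorem, applied to the time integral of (5.1), therefore gives a solution on a short interval, as in [9, Section 2].

### 5.2. Uniform estimates for approximate solutions

Put $K=|v|^2/2$ and choose $\varphi=v$ in (5.1). Since $V$ vanishes at $z\in\{0,1\}$, the two transport terms add up to

$$\int_\Omega\big(\rho v\cdot\nabla K+\rho V\cdot\nabla\partial_zK\big)=\int_\Omega\rho\bar v\cdot\nabla K.$$

We subtract (3.1) tested with $K$, and add (3.1) tested with $P'(\rho)$. This gives

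$$\frac{dE}{dt}+\mathfrak a(v,v)+\varepsilon\int_\Omega\big(\rho|\nabla v|^2+P''(\rho)|\nabla\rho|^2\big)=\int_\Omega\rho b\cdot v.\tag{5.3}$$

Hence (3.4) holds uniformly in $n$. For fixed $n$, it bounds $A(t)$. By (5.2) and the bound for the kinetic energy, $v$ stays bounded in $X_n$. The solution therefore extends to $[0,T]$.

Testing (3.1) with $\rho$ and with $\log\rho$ gives (3.3). For $q\ge2$ and $s=\rho^{q/2}$, Ladyzhenskaya's inequality on $\mathbb T^2$ yields

$$\frac d{dt}\|s\|_2^2+\frac{4(q-1)}q\,\varepsilon\|\nabla s\|_2^2=-(q-1)\int_{\mathbb T^2}s^2\operatorname{div}\bar v\le C_q\|\operatorname{div}\bar v\|_2\,\|s\|_2\,\|s\|_{H^1}.$$

By Young's inequality and Gronwall's lemma, $\rho$ is bounded in $L^\infty(0,T;L^q)\cap L^2(0,T;H^1)$ for every $q<\infty$, uniformly in $n$.

### 5.3. Limit $n\to\infty$

Denote the approximate solutions by $(\rho_n,v_n)$. The Aubin–Lions lemma and the preceding bounds give, for a subsequence and every $q<\infty$,

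$$\rho_n\to\rho\quad\text{in }L^q(Q)\cap C_{\rm weak}([0,T];L^q),\qquad v_n\rightharpoonup v\quad\text{in }L^2(0,T;H^1(\Omega)).$$

Since $p$ is bounded by a polynomial, $p(\rho_n)\to p(\rho)$ in $L^1(Q)$.

The sequence $\sqrt{\rho_n}v_n$ is bounded in $L^\infty(0,T;L^2(\Omega))\cap L^2(0,T;L^5(\Omega))$, and hence in $L^{16/5}(\Omega_T)$. It follows that $\rho_nv_n$ is bounded in $L^3(\Omega_T)$. In particular, for fixed $\varphi\in X_m$ and $n\ge m$, all terms of (5.1) are bounded in $L^1(0,T)$.

Lemma 2.3 now gives $\sqrt{\rho_n}v_n\to\sqrt\rho v$ in $L^2(\Omega_T)$. With the $L^3$ bound, we deduce that $\rho_nv_n\to\rho v$ in $L^2(\Omega_T)$. Thus also $\rho_nV_n\to\rho V$ in $L^2(\Omega_T)$.

These convergences allow us to pass to the limit in (3.1) and (5.1). By density, the limit equation holds for all smooth test functions. The energy inequality follows from (5.3), and the inequalities (3.3) persist, by lower semicontinuity. Proposition 3.1 is proved. ∎

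## 6. Weak–strong uniqueness

We prove Theorem 1.5 by the relative energy method [8, 10]. Let $(\rho,v)$ be a finite-energy weak solution, and put $e=v-U$. Let $V_U$ and $V_e$ be built from $U$ and $e$ in the same way as $V$ is built from $v$. The vertical velocity of the classical solution is $w_U=-r^{-1}\operatorname{div}(rV_U)$. Define

$$\mathcal E=\int_\Omega\Big(\frac12\rho|e|^2+P(\rho)-P(r)-P'(r)(\rho-r)\Big).$$

Since $\gamma>2$ and $r$ is bounded away from zero and infinity, with $L=2\max r$ we have

$$\|\rho-r\|_2^2+\|\rho1_{\{\rho>L\}}\|_\gamma^\gamma\le C\mathcal E.\tag{6.1}$$

For $C^1$ functions $\psi$ with $\nabla\partial_z\psi$ continuous, (1.5) gives

$$\frac d{dt}\int_\Omega\rho\psi=\int_\Omega\big(\rho(\partial_t\psi+v\cdot\nabla\psi)+\rho V\cdot\nabla\partial_z\psi\big).$$

We use this identity with $\psi=|U|^2/2-P'(r)$, add (1.7), and subtract (1.6) tested with $U$. Then we insert the equations

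$$\partial_tU+U\cdot\nabla U+w_U\partial_zU+\nabla P'(r)=r^{-1}\mathcal LU+F(U),\qquad(\partial_t+\bar U\cdot\nabla)P'(r)=-p'(r)\operatorname{div}\bar U.$$

The forces cancel because $(F(v)-F(U))\cdot e=0$. For a.e. $\tau$, the result is

$$\mathcal E(\tau)+\int_0^\tau\mathfrak a(e,e)\,dt\le\int_0^\tau(R_1+R_2)\,dt,$$

where

$$R_1=-\int_\Omega\Big(\rho e\cdot(e\cdot\nabla)U+\big(p(\rho)-p(r)-p'(r)(\rho-r)\big)\operatorname{div}U+\frac{\rho-r}r\,e\cdot\mathcal LU\Big),$$

$$R_2=\int_\Omega\big(\rho w_U\,e\cdot\partial_zU-\rho V\cdot\nabla(e\cdot\partial_zU)\big).$$

By (6.1), $|R_1|\le C\mathcal E+C\mathcal E^{1/2}\|e\|_{H^1(\Omega)}$.

In $R_2$ we use $V=V_U+V_e$ and $rw_U=-\operatorname{div}(rV_U)$ to write

$$R_2=\int_\Omega(\rho-r)\big(w_U\,e\cdot\partial_zU-V_U\cdot\nabla(e\cdot\partial_zU)\big)-\int_\Omega\rho V_e\cdot\nabla(e\cdot\partial_zU).$$

The first integral is at most $C\mathcal E^{1/2}\|e\|_{H^1(\Omega)}$. For the second, note that $|V_e|\le\|e\|_{L^2(0,1)}$. The norm of the latter function in $L^q(\mathbb T^2)$ is at most $C_q\|e\|_{H^1(\Omega)}$ for every $q<\infty$. Splitting at $\rho=L$ and using (6.1), we find

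$$\|\rho V_e\|_{L^2(\Omega)}\le C\mathcal E^{1/2}+C\mathcal E^{1/\gamma}\|e\|_{H^1(\Omega)}.$$

The function $\mathcal E$ is essentially bounded. Hence (2.7) and Young's inequality give, for a.e. $\tau$,

$$\mathcal E(\tau)+\frac12\int_0^\tau\mathfrak a(e,e)\,dt\le\Phi(\tau):=C\int_0^\tau\big(\mathcal E+\mathcal E^{1/\gamma}\mathfrak a(e,e)\big)\,dt.$$

The function $\Phi$ is continuous and nondecreasing, and $\Phi(0)=0$. Let $\tau_0$ be its largest zero, and suppose that $\tau_0<T$. On a slightly longer interval $[0,\tau_1]$, we have $C\mathcal E^{1/\gamma}\le C\Phi^{1/\gamma}\le1/4$ almost everywhere. The last term of $\Phi$ is then absorbed by the left-hand side, and Gronwall's lemma gives $\mathcal E=0$ on $(0,\tau_1)$. Thus $\Phi(\tau_1)=0$, a contradiction.

We conclude that $\mathcal E=0$ and $\mathfrak a(e,e)=0$ for a.e. time. By (6.1) and (2.7), $\rho=r$ and $v=U$. ∎

## References

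1. D. Bresch and P.-E. Jabin. Global existence of weak solutions for compressible Navier–Stokes equations: thermodynamically unstable pressure and anisotropic viscous stress tensor. *Ann. of Math.* 188 (2018), 577–684.
2. M. Bulíček, A. Jüngel, M. Pokorný, and N. Zamponi. Existence analysis of a stationary compressible fluid model for heat-conducting and chemically reacting mixtures. *J. Math. Phys.* 63 (2022), 051501.
3. C. Cao and E. S. Titi. Global well-posedness of the three-dimensional viscous primitive equations of large scale ocean and atmosphere dynamics. *Ann. of Math.* 166 (2007), 245–267.
4. J.-M. Delort. Existence de nappes de tourbillon en dimension deux. *J. Amer. Math. Soc.* 4 (1991), 553–586.
5. R. J. DiPerna and P.-L. Lions. Ordinary differential equations, transport theory and Sobolev spaces. *Invent. Math.* 98 (1989), 511–547.
6. M. Ersoy and T. Ngom. Existence of a global weak solution to compressible primitive equations. *C. R. Math. Acad. Sci. Paris* 350 (2012), 379–382.
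7. M. Ersoy, T. Ngom, and M. Sy. Compressible primitive equations: formal derivation and stability of weak solutions. *Nonlinearity* 24 (2011), 79–96.
8. E. Feireisl, B. J. Jin, and A. Novotný. Relative entropies, suitable weak solutions, and weak-strong uniqueness for the compressible Navier–Stokes system. *J. Math. Fluid Mech.* 14 (2012), 717–730.
9. E. Feireisl, A. Novotný, and H. Petzeltová. On the existence of globally defined weak solutions to the Navier–Stokes equations. *J. Math. Fluid Mech.* 3 (2001), 358–392.
10. H. Gao, Š. Nečasová, and T. Tang. On weak-strong uniqueness and singular limit for the compressible primitive equations. *Discrete Contin. Dyn. Syst.* 40 (2020), 4287–4305.
11. B. V. Gatapov and A. V. Kazhikhov. Existence of a global solution to one model problem of atmosphere dynamics. *Siberian Math. J.* 46 (2005), 805–812.
12. G. Hong, H. Peng, and C. Zhu. Global renormalized finite-energy weak solutions to the three-dimensional compressible Navier–Stokes system on tori for $\gamma>4/3$. arXiv:2611.25843.
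13. P.-L. Lions. *Mathematical Topics in Fluid Mechanics. Vol. 2: Compressible Models.* Oxford University Press, 1998.
14. J.-L. Lions, R. Temam, and S. Wang. New formulations of the primitive equations of atmosphere and applications. *Nonlinearity* 5 (1992), 237–288.
15. X. Liu and E. S. Titi. Global existence of weak solutions to the compressible primitive equations of atmospheric dynamics with degenerate viscosities. *SIAM J. Math. Anal.* 51 (2019), 1913–1964.
16. X. Liu and E. S. Titi. Local well-posedness of strong solutions to the three-dimensional compressible primitive equations. *Arch. Ration. Mech. Anal.* 241 (2021), 729–764.
17. H. Triebel. *Theory of Function Spaces.* Birkhäuser, 1983.
18. F. Wang, C. Dou, and Q. Jiu. Global existence of weak solutions to 3D compressible primitive equations with degenerate viscosity. *J. Math. Phys.* 61 (2020), 021507.
19. C. Yu. Endpoint compactness and finite-energy weak solutions for the 2D isothermal compressible Navier–Stokes. arXiv:2610.12387.
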